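\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[left=3cm,top=3.8cm,right=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\KL}{\mathsf{D}}

\DeclareMathOperator{\hdim}{dim_H}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}

\title{The discretized unit distance problem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We find the optimal exponent in Falconer's estimate for the mass of pairs at distance $1\pm\delta$, for $\alpha$-dimensional measures on $\mathbb{R}^d$ with $d\ge 4$ and $\alpha\le (d-1)/2-O(1/d)$. This covers all but a vanishing part of the range in which the Fourier-analytic bound is vacuous. The answer depends on the parity of $d$. It comes from a sharp incidence bound between points and unit spheres, which also gives lower bounds for the Hausdorff dimension of distance sets. For an arbitrary polynomial family of hypersurfaces, we give a necessary and sufficient condition for a power saving over the trivial incidence bound. The proofs rest on an entropy inequality that bounds the information carried by a random neighbor of a point in terms of the volume of a convex body.
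\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}

\subsection{Unit distances and distance sets}

Call a measure $\mu$ on $\R^d$ \emph{$\alpha$-Frostman} if $\mu(B(x,r))\le r^\alpha$ for all $x$ and all $r>0$. Let $\theta_d(\alpha)$ be the supremum of the numbers $\theta\ge 0$ for which
\begin{equation} \label{eq:falconer-estimate}
(\mu\times\mu)\big\{(x,y): \big||x-y|-1\big|\le\delta\big\}\le C_\theta\,\delta^{\theta}
\end{equation}
for all $\delta\in(0,1)$ and all $\alpha$-Frostman measures $\mu$ on $B(0,2)$. Finding $\theta_d(\alpha)$ is the fractal counterpart of the unit distance problem of Erd\H{o}s. It is also where the distance set problem began. If $\hdim(A)>\alpha$, then the set $\Delta(A)=\{|x-y|:x,y\in A\}$ has Hausdorff dimension at least $\theta_d(\alpha)$, and the Fourier-analytic argument of K.~Falconer \cite{Falconer85} gives
\begin{equation} \label{eq:fourier-bound}
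\theta_d(\alpha)\ge \min\Big\{1,\ \alpha-\frac{d-1}{2}\Big\}.
\end{equation}

Falconer's conjecture that $\Delta(A)$ has positive length when $\hdim(A)>d/2$ has very recently been settled by OpenAI \cite{OpenAI26}; see also \cite{BIY26, ILLLR26}. That theorem does not decide \eqref{eq:falconer-estimate}, which concerns one fixed distance and all pairs of points. Indeed, examples of P.~Mattila show that for $d=2,3$ the value $\theta=1$ is not admissible below $\alpha=(d+1)/2$; see \cite{IosevichSenger16, DFGMMPS16} for these and related constructions.

We are concerned with the range $\alpha\le (d-1)/2$, where \eqref{eq:fourier-bound} says nothing. In $\R^4$, two circles of radius $1/\sqrt{2}$ in orthogonal planes are at constant distance $1$. This construction of Lenz \cite{Erdos60} shows that $\theta_d(\alpha)=0$ for $\alpha\le\lfloor d/2\rfloor-1$. D.~Oberlin and R.~Oberlin \cite{OberlinOberlin15}, who studied the problem in its discretized form, obtained non-trivial bounds below $(d-1)/2$ in dimensions $2$ and $3$. To our knowledge, for $d\ge 4$ it was not known that $\theta_d(\alpha)>0$ at any point of the window
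\begin{equation} \label{eq:window}
\lfloor d/2\rfloor-1<\alpha\le (d-1)/2.
\end{equation}
Our main result gives the exact value of $\theta_d$ on this window, apart from an interval of length $O(1/d)$ at its right end.

\begin{theorem} \label{thm:main}
Let $d\ge 4$.
\begin{enumerate}[\rm(i)]
\item If $d$ is even and $\frac{d-2}{2}\le\alpha\le\frac{d-1}{2}-\frac{2}{d+2}$, then
\[
\theta_d(\alpha)=\alpha-\frac{d-2}{2}.
\]
\item If $d$ is odd and $\frac{d-3}{2}\le\alpha\le\frac{d-1}{2}-\frac{4}{d+1}$, then
\[
\theta_d(\alpha)=\frac12\Big(\alpha-\frac{d-3}{2}\Big).
\]
\end{enumerate}
On the rest of the window \eqref{eq:window}, one has $\frac12-\frac{1}{\lfloor d/2\rfloor+1}\le\theta_d(\alpha)\le\frac12$.
\end{theorem}

In even dimensions the extremal measures are unions of Lenz configurations. In odd dimensions they combine Lenz's spheres with the slats of a ``train track'', as in \cite{KatzTao01}.

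The theorem has a consequence for distance sets. P.~Shmerkin \cite{Shmerkin23} proved that $\hdim(\Delta(A))\ge \alpha/d+c$ when $\hdim(A)\ge\alpha>d-2$, by means of a nonlinear version of Bourgain's projection theorem. The following bound applies to much smaller sets.

\begin{corollary} \label{cor:distance-sets}
Let $d\ge 4$, let $m=\lfloor d/2\rfloor$, and let $A\subset\R^d$ be a Borel set with $\hdim(A)=m-1+t$, where $t>0$. Put $\lambda=t$ if $d$ is even and $\lambda=t/2$ if $d$ is odd. Then
\[
\hdim(\Delta(A))\ge\min\Big\{\lambda,\ \frac12-\frac{1}{m+1}\Big\}.
\]
\end{corollary}

\begin{remark}
These results fall short of a full solution. We do not determine $\theta_d$ between the range of Theorem \ref{thm:main} and $(d+1)/2$, and we prove nothing sharp for $d=3$. We also do not claim that Corollary \ref{cor:distance-sets} is optimal. The proofs use no sum-product theorem, and we expect that one is needed to go much further.
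\end{remark}

\subsection{Incidences with spheres and with polynomial families}

The role of parity becomes clear when the two points are drawn from different measures. We say that $\mu$ is \emph{$(\delta,\alpha)$-Frostman} if $\mu(B(x,r))\le r^\alpha$ for all $x$ and all $r\ge\delta$, and we write $\|\mu\|$ for its total mass.

\begin{theorem} \label{thm:incidence}
Let $\alpha=p-1+a$ and $\beta=q-1+b$, where $p,q\ge 2$ are integers and $a,b\in(0,1]$. Suppose that $p+q\in\{d-1,d\}$, and set
\[
\kappa=\begin{cases} a+b & \text{if } p+q=d,\\ \min\{a,b\} & \text{if } p+q=d-1.\end{cases}
\]
Assume that $\kappa\le\min\big\{\frac{p-1}{p+1},\frac{q-1}{q+1}\big\}$. Then for every $\e>0$ there is $C_\e$ such that the following holds. If $\delta\in(0,1)$ and $\mu,\nu$ are measures on $B(0,2)\subset\R^d$ that are $(\delta,\alpha)$-Frostman and $(\delta,\beta)$-Frostman respectively, then
\begin{equation} \label{eq:incidence}
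(\mu\times\nu)\big\{(x,y):\big||x-y|-1\big|\le\delta\big\}\le C_\e\,\delta^{\kappa/2-\e}\,\big(\|\mu\|\,\|\nu\|\big)^{1/2}.
\end{equation}
\end{theorem}

We make two remarks on this statement.

\begin{remark} \label{rem:sharp}
The exponent $\kappa/2$ is sharp. Take spheres of radius $1/\sqrt2$, centered at the origin, in complementary orthogonal subspaces. If $p+q=d$, let them have dimensions $p-1$ and $q-1$, and give them uniform measures of masses $c\delta^a$ and $c\delta^b$. If $p+q=d-1$ and $a\le b$, let them have dimensions $p-1$ and $q$, and give them masses $c\delta^a$ and $c$. For small $c$ the Frostman conditions hold, and every pair of points is at distance $1$. When $p+q\le d-2$, spheres of dimensions $p$ and $q$ show that there is no power saving at all.
\end{remark}

\begin{remark}
Sharp incidence bounds for lines in the plane under conditions of this type are due to Y.~Fu and K.~Ren \cite{FuRen24}. Sharp Furstenberg estimates for hyperplanes were recently obtained by M.~Cs\"ornyei and D.~Stull \cite{CsornyeiStull26} and by P.~Nie \cite{Nie26}. Theorem \ref{thm:incidence} does not follow by viewing spheres as hyperplanes in $\R^{d+1}$, because there a $p$-plane can lie in every member of a $q$-dimensional family of hyperplanes. Nor does it hold for all curved surfaces. If $p+q=d-1$, the differences between the points $(0,v,|v|^2)$, $v\in\R^q$, and the points $(u,0,-|u|^2)$, $u\in\R^p$, all lie on one paraboloid.
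\end{remark}

Complete bipartite configurations of this kind turn out to be the only obstruction to a power saving, for any polynomial family of hypersurfaces. In contrast with the incidence theorem of \cite{Shmerkin23}, the next result assumes no transversality, although its scope is limited to polynomials.

\begin{theorem} \label{thm:polynomial}
Let $F$ be a real polynomial on $\R^{d_1}\times\R^{d_2}$, let $U_i\subset\R^{d_i}$ be closed balls, and let $0<\alpha\le d_1$, $0<\beta\le d_2$. Exactly one of the following holds.
\begin{enumerate}[\rm(i)]
\item $F$ vanishes on $A\times B$ for some compact sets $A\subset U_1$, $B\subset U_2$ with $\mathcal{H}^{\lceil\alpha\rceil}(A)>0$ and $\mathcal{H}^{\lceil\beta\rceil}(B)>0$.
\item There are $c,C>0$ such that $(\mu\times\nu)\{|F|\le\delta\}\le C\delta^c$ for all $\delta\in(0,1)$, all $\alpha$-Frostman measures $\mu$ on $U_1$, and all $\beta$-Frostman measures $\nu$ on $U_2$.
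\end{enumerate}
\end{theorem}

\subsection{Strategy of proof}

Choose a random pair $(X,Y)$ at distance approximately $1$. Then choose further neighbors $Y_1,Y_2,\ldots$ of $X$, which we call pins, and reveal them one at a time. Each pin confines $X$ to a slab. The pins revealed so far therefore confine $X$ to a convex body, intersected with the sphere about $Y$. Counting common neighbors in this way goes back to K\H{o}v\'ari, S\'os and Tur\'an \cite{KST54}. The use of entropy and conditionally independent copies is borrowed from work on Sidorenko's conjecture \cite{Szegedy14}.

The classical argument pays the same price for every pin. It cannot be sharp here, since in a Lenz configuration the additional pins say nothing about $X$. Our main observation is that, at a suitably chosen scale $\delta$, a pin that divides the volume of the convex body by $M$ carries at most about $\theta\log M$ bits of information on $X$, where $\theta=\kappa/2$. These costs telescope, so only the first and the last body matter.

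We run the same process with $X$ and $Y$ interchanged. The last body on each side lies in a dilate of the polar of the first body on the other side, and this bounds the product of the four volumes. What remains is to estimate the Frostman mass of the intersection of a convex body with a thin spherical shell. This is the step where spheres behave better than hyperplanes, and it is also the source of the restriction on $\kappa$.

\subsection{Structure of the paper and further results}

Section \ref{sec:preliminaries} collects notation and basic facts on entropy and convexity. Section \ref{sec:cells} contains the geometric estimate, Proposition \ref{prop:cell}. Theorems \ref{thm:incidence} and \ref{thm:main} are proved in Section \ref{sec:proofs}. In Section \ref{sec:applications} we deduce Corollary \ref{cor:distance-sets} and a bound for finite sets, and we prove Theorem \ref{thm:polynomial}. We also show there that \eqref{eq:falconer-estimate} with $\theta=1$ fails for $\alpha<7/3$ in $\R^4$ and for $\alpha<8/3$ in $\R^5$.

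\section{Notation and preliminary results}
\label{sec:preliminaries}

\subsection{Notation}

We write $A\lesssim B$ or $A=O(B)$ when $|A|\le CB$. The constant may depend on the dimensions and exponents, and any other dependence is stated. Logarithms are in base $2$. Balls are closed, $|S|$ denotes Lebesgue measure, and $\cN(S,\rho)$ is the least number of balls of radius $\rho$ that cover $S$. For $\rho>0$ we put
\[
G_\rho=\big\{(x,y):\big||x-y|^2-1\big|\le\rho\big\},\qquad G_\rho(x)=\{y:(x,y)\in G_\rho\}.
\]

A semialgebraic set has \emph{bounded complexity} if the number and degrees of the polynomials defining it are bounded. Such sets have boundedly many connected components, and their projections, boundaries and intersections with affine subspaces have bounded complexity. We refer to \cite{BCR98} for these facts.

\subsection{Relative entropy}

All random variables in this subsection take finitely many values. Suppose that $Z$ takes values in the support of a finitely supported measure $\sigma$. For another random variable $\cF$, define
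\[
\KL_\sigma(Z\mid\cF)=\E\log\frac{1}{\sigma(\{Z\})}-H(Z\mid\cF),
\]
where $H$ is Shannon entropy. We use two properties.
\begin{enumerate}[(A)]
\item \label{it:chain} For any $T$,
\[
\KL_\sigma(Z\mid\cF,T)-\KL_\sigma(Z\mid\cF)=I(Z;T\mid\cF)\in[0,H(T)].
\]
The mutual information $I(Z;T\mid\cF)$ is symmetric in $Z$ and $T$. It vanishes when they are conditionally independent given $\cF$.
\item \label{it:support} If a random set $S$ almost surely contains the support of the conditional law of $Z$ given $\cF$, then
\[
\KL_\sigma(Z\mid\cF)\ge\E\log\frac{1}{\sigma(S)}.
\]
Equality holds if this conditional law is the normalized restriction of $\sigma$ to $S$.
\end{enumerate}
The first is the chain rule, and the second is Jensen's inequality.

\subsection{Convex bodies}

By a \emph{body} we mean a compact convex subset of $\R^d$ with non-empty interior that is symmetric about the origin. By John's theorem, every body $Q$ lies in a centered ellipsoid of volume $O(|Q|)$ and contains one of volume $\gtrsim|Q|$. It follows that, for bodies $Q$ and $V$,
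\begin{equation} \label{eq:polar}
|u\cdot v|\le\rho\ \text{ for all } u\in Q,\ v\in V\quad\Longrightarrow\quad |Q|\,|V|\lesssim\rho^d.
\end{equation}
Next, let $v\in\R^d$ and $h=\max_{u\in Q}|u\cdot v|$. Then
\begin{equation} \label{eq:slab}
|\{u\in Q:|u\cdot v|\le 2\delta\}|\lesssim\frac{\delta}{\max\{\delta,h\}}\,|Q|.
\end{equation}
Indeed, among the sections of $Q$ orthogonal to $v$ the central one is the largest, and $Q$ contains the cone over this section with apex at a point where $h$ is attained.

The next lemma says that a random point is usually controlled by a large sample.

\begin{lemma} \label{lem:sample}
Let $Z_0,\ldots,Z_n$ be exchangeable random points in $\R^d$. With probability at least $1-\frac{d+1}{n+1}$,
\[
Z_0-Z_1\in(d+1)\conv\{\pm(Z_i-Z_1):1\le i\le n\}.
\]
\end{lemma}
\begin{proof}
Call an index $i$ exceptional if $Z_i$ is not an affine combination, with coefficients in $[-1,1]$, of at most $d+1$ points $Z_j$ with $j\neq i$. Among the simplices with vertices in $\{Z_0,\ldots,Z_n\}$ that span the affine hull of this set, choose one of largest volume. By Cramer's rule, every $Z_i$ has barycentric coordinates in $[-1,1]$ with respect to it. So at most $d+1$ indices are exceptional. By exchangeability, $0$ is exceptional with probability at most $(d+1)/(n+1)$. If it is not, then $Z_0-Z_1=\sum_{i\ge1}c_i(Z_i-Z_1)$ with $\sum|c_i|\le d+1$.
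\end{proof}

\section{Frostman measures of spherical cells}
\label{sec:cells}

The goal of this section is the following estimate.

\begin{prop} \label{prop:cell}
Let $\alpha=p-1+a$, where $2\le p\le d$ is an integer and $0<a\le\kappa\le\frac{p-1}{p+1}$. Let $\delta\le 1/4$, let $\mu$ be $(\delta,\alpha)$-Frostman, and let $Q$ be a body containing $B(0,\delta/2)$. Then for all $x,y\in\R^d$,
\[
\mu\big((x+Q)\cap G_\delta(y)\big)\lesssim\delta^{a}\big(\delta^{p-d}|Q|\big)^{\kappa}.
\]
\end{prop}

We begin with a covering lemma. It is a form of Vitushkin's bound for metric entropy (see \cite{YomdinComte04}), and we include the short proof. For $0\le i\le d$, let $v_i(S)$ be the largest $i$-dimensional measure of a projection of $S$ onto $i$ of the coordinates, with $v_0(S)=1$.

\begin{lemma} \label{lem:vitushkin}
If $S\subset\R^d$ is a compact semialgebraic set of bounded complexity, then
\[
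\cN(S,\rho)\lesssim\sum_{i=0}^d v_i(S)\,\rho^{-i}\quad\text{for all }\rho>0.
\]
\end{lemma}
\begin{proof}
Translate the grid of closed cubes of side $\rho$ by a uniformly random vector in $[0,\rho)^d$. In each cube that meets $S$, choose a face of least dimension that meets $S$, and let $P$ be its affine span. The relative boundary of this face misses $S$. Hence its relative interior contains a connected component of $S\cap P$. Each face belongs to at most $2^d$ cubes, and $S\cap P$ has $O(1)$ components. So the number of cubes that meet $S$ is at most a constant times the number of grid flats that meet $S$, counting flats of all dimensions from $0$ to $d$. Among the grid flats obtained by fixing a given set of $i$ coordinates, the expected number that meet $S$ is at most $v_i(S)\rho^{-i}$.
\end{proof}

\begin{lemma} \label{lem:interpolation}
Let $\alpha=p-1+a$ with $0<a\le\kappa\le1$, and let $\mu$ be $(\delta,\alpha)$-Frostman. Let $S$ be a compact semialgebraic set of bounded complexity, and let $D=\max\{\delta,\diam(S)\}$. Then
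\[
\mu(S)\lesssim\delta^{\alpha}\,\cN(S,\delta)^{\kappa}\,(D/\delta)^{(1-\kappa)(p-1)}.
\]
\end{lemma}
\begin{proof}
Write $N=\cN(S,\delta)$ and $L=(D/\delta)^{p-1}$. If $N\le L$, then $\mu(S)\le\delta^\alpha N\le\delta^\alpha N^\kappa L^{1-\kappa}$, as required.

Suppose that $N>L$, and let $\rho=\min\{D,\delta N/L\}\ge\delta$. We claim that
\begin{equation} \label{eq:cover-rho}
\cN(S,\rho)\lesssim(D/\rho)^{p-1}.
\end{equation}
This is clear if $\rho=D$. Otherwise we apply Lemma \ref{lem:vitushkin}. For $i\le p-1$ we use $v_i(S)\lesssim D^i$. For $i\ge p$ we use $v_i(S)\lesssim N\delta^i$, which gives
\[
v_i(S)\rho^{-i}\lesssim N(\delta/\rho)^p=L(\delta/\rho)^{p-1}=(D/\rho)^{p-1}.
\]
This proves \eqref{eq:cover-rho}. Since $N/L>1$ and $a\le\kappa$, we conclude that
\[
\mu(S)\lesssim D^{p-1}\rho^{a}\le\delta^\alpha L(N/L)^a\le\delta^\alpha L(N/L)^\kappa. \qedhere
\]
\end{proof}

The curvature of the sphere enters through the next lemma.

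\begin{lemma} \label{lem:shell}
Let $\delta\le1/4$, and let $Q$ be a body containing $B(0,\delta/2)$. Put $S=(x+Q)\cap G_\delta(y)$ and $D=\max\{\delta,\diam(S)\}$. Then
\[
\cN(S,\delta)\lesssim\delta^{1-d}\,D^{-2}\,|Q|.
\]
\end{lemma}
\begin{proof}
Let $f(z)=|z-y|^2-1$, and consider the convex set $K=(x+2Q)\cap\{f\le3\delta\}$. The $(\delta/2)$-neighborhood of $S$ lies in $K\cap\{f\ge-3\delta\}$. It therefore suffices to show that this last set has volume $O(\delta D^{-2}|K|)$.

This is trivial if $D^2\le100\delta$. Otherwise, let $z_0\in K$ be the midpoint of two points of $S$ at distance $D$. Then $f(z_0)\le\delta-D^2/4\le-D^2/5$. Put $\tau=40\delta/D^2<1$. By convexity, every $z\in K$ satisfies
\[
f\big((1-\tau)z+\tau z_0\big)\le3\delta-8\delta<-3\delta.
\]
Thus $K\cap\{f\ge-3\delta\}$ is disjoint from $(1-\tau)K+\tau z_0$, which is a subset of $K$. Its volume is therefore at most $(1-(1-\tau)^d)|K|\le d\tau|K|$.
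\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cell}]
By John's theorem we may assume that $Q$ is an ellipsoid. Then $S=(x+Q)\cap G_\delta(y)$ has bounded complexity. Lemmas \ref{lem:interpolation} and \ref{lem:shell} give
\[
\mu(S)\lesssim\delta^{\alpha+\kappa(1-d)-(1-\kappa)(p-1)}\,|Q|^{\kappa}\,D^{(1-\kappa)(p-1)-2\kappa}.
\]
The exponent of $\delta$ equals $a+\kappa(p-d)$. The exponent of $D$ is non-negative because $\kappa\le\frac{p-1}{p+1}$, and $D\lesssim1$.
\end{proof}

\section{Proof of main results}
\label{sec:proofs}

\subsection{The cost of a pin}
\label{subsec:pin}

Throughout this subsection, $\mu$ and $\nu$ are finitely supported measures on $B(0,2)$, and $\Gamma(\rho)=(\mu\times\nu)(G_\rho)$. We fix $\theta>0$ and a dyadic scale $\delta\le1/4$ such that $\Gamma(\delta)>0$ and
\begin{equation} \label{eq:extremal}
\Gamma(\rho)\le(\rho/\delta)^\theta\,\Gamma(\delta)\quad\text{for all dyadic }\rho\ge\delta.
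\end{equation}
Let $P$ be the normalized restriction of $\mu\times\nu$ to $G_\delta$, and write $\ell=\log\log(1/\delta)\ge1$.

\begin{lemma} \label{lem:pin}
Let $(X,Y')$ have law $P$, and let $\cF$ be a finitely valued random variable that is conditionally independent of $Y'$ given $X$. Let $X'$ be a copy of $X$ given $\cF$; that is, conditionally on $\cF$, it has the same law as $X$ and is independent of all the other variables. Let $R$ be the least dyadic number such that $R\ge\delta$ and $(X',Y')\in G_R$. Then
\[
I(X;Y'\mid\cF)\le\theta\,\E\log(R/\delta)+O(\ell).
\]
\end{lemma}
\begin{proof}
By \eqref{it:chain},
\[
I(X;Y'\mid\cF)=\KL_\nu(Y'\mid\cF,X)-\KL_\nu(Y'\mid\cF).
\]
Given $(\cF,X)$, the law of $Y'$ is the normalized restriction of $\nu$ to $G_\delta(X)$. Since $X'$ and $X$ have the same law, \eqref{it:support} gives
\[
\KL_\nu(Y'\mid\cF,X)=\E\log\frac{1}{\nu(G_\delta(X'))}.
\]
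The variable $R$ takes $O(\log(1/\delta))$ values, and $X'$ is independent of $Y'$ given $\cF$. Hence \eqref{it:chain} and \eqref{it:support} give
\[
\KL_\nu(Y'\mid\cF)\ge\KL_\nu(Y'\mid\cF,X',R)-O(\ell)\ge\E\log\frac{1}{\nu(G_R(X'))}-O(\ell).
\]
Therefore
\begin{equation} \label{eq:pin-ratio}
I(X;Y'\mid\cF)\le\E\log\frac{\nu(G_R(X'))}{\nu(G_\delta(X'))}+O(\ell).
\end{equation}
The law of $X'$ has density $\nu(G_\delta(\cdot))/\Gamma(\delta)$ with respect to $\mu$. So for each fixed dyadic $\rho\ge\delta$, the hypothesis \eqref{eq:extremal} yields
\[
\E\,\frac{\nu(G_\rho(X'))}{\nu(G_\delta(X'))}\le\frac{\Gamma(\rho)}{\Gamma(\delta)}\le(\rho/\delta)^\theta.
\]
Summing over the possible values of $R$ and using Jensen's inequality, we obtain
\[
\E\log\left((\delta/R)^\theta\,\frac{\nu(G_R(X'))}{\nu(G_\delta(X'))}\right)\le O(\ell).
\]
Together with \eqref{eq:pin-ratio}, this proves the lemma.
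\end{proof}

We now set up the sampling process. Fix an integer $n>d$, and let $(X,Y)$ have law $P$. Given $(X,Y)$, choose independently
\begin{itemize}
\item points $X_1,\ldots,X_n$, each with the conditional law of $X$ given $Y$;
\item points $Y_1,\ldots,Y_n$, each with the conditional law of $Y$ given $X$.
\end{itemize}
Put
\[
W_0=(d+1)\conv\{\pm(X_i-X_1):1\le i\le n\}+B(0,\delta),
\]
and let $\xi$ be the indicator of the event $X-X_1\in W_0$. Define $W=W_0$ if $\xi=1$, and $W=B(0,4)$ if $\xi=0$. In both cases $W$ is a body determined by $(X_1,\ldots,X_n,\xi)$, and
\[
X-X_1\in W,\qquad B(0,\delta)\subset W\subset B(0,O(1)).
\]
Define $V_0$ and $V$ in the same way from $Y,Y_1,\ldots,Y_n$. By Lemma \ref{lem:sample},
\begin{equation} \label{eq:bad-event}
\PP(W\ne W_0)\lesssim1/n,\qquad\PP(V\ne V_0)\lesssim1/n.
\end{equation}
For $0\le j\le n$, consider the bodies
\[
Q_j=\{u\in2W:|u\cdot(Y_i-Y)|\le2\delta\text{ for }1\le i\le j\}.
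\]
Each of them contains $B(0,\delta/2)$. Finally, let $Q=Q_n$ and $S=(X+Q)\cap G_\delta(Y)$.

\begin{prop} \label{prop:telescope}
With this notation,
\begin{equation} \label{eq:telescope}
\log\frac{\Gamma(\delta)}{\|\nu\|}\le\E\log\mu(S)+\theta\,\E\log\frac{|W|}{|Q|}+O(n\ell),
\end{equation}
and
\begin{equation} \label{eq:duality}
\E\log\big(|Q|\,|V|\big)\le d\log\delta+O\Big(1+\frac{\log(1/\delta)}{n}\Big).
\end{equation}
\end{prop}
\begin{proof}
For $0\le j\le n$, let
\[
\cF_j=(Y,X_1,\ldots,X_n,\xi,Y_1,\ldots,Y_j).
\]
The points $X_i$ are independent of $X$ given $Y$, and $H(\xi)\le1$. The law of $Y$ has density $\mu(G_\delta(\cdot))/\Gamma(\delta)$ with respect to $\nu$. So \eqref{it:chain}, \eqref{it:support} and Jensen's inequality give
\begin{equation} \label{eq:start}
\KL_\mu(X\mid\cF_0)\le\E\log\frac{1}{\mu(G_\delta(Y))}+1\le\log\frac{\|\nu\|}{\Gamma(\delta)}+1.
\end{equation}

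We will use the identity
\begin{equation} \label{eq:identity}
|x'-y'|^2-|x-y'|^2-|x'-y|^2+|x-y|^2=-2(x'-x)\cdot(y'-y).
\end{equation}
Let $x'$ lie in the support of the conditional law of $X$ given $\cF_j$. Both $x'$ and $X$ belong to $X_1+W$, to $G_\delta(Y)$, and to $G_\delta(Y_i)$ for $1\le i\le j$. By \eqref{eq:identity},
\begin{equation} \label{eq:support}
x'\in(X+Q_j)\cap G_\delta(Y).
\end{equation}
Taking $j=n$ and using \eqref{it:support}, we get
\begin{equation} \label{eq:end}
\KL_\mu(X\mid\cF_n)\ge\E\log\frac{1}{\mu(S)}.
\end{equation}

Now let $j<n$. The pair $(X,Y_{j+1})$ has law $P$, and $Y_{j+1}$ is independent of $\cF_j$ given $X$. Thus Lemma \ref{lem:pin} applies with $Y'=Y_{j+1}$ and $\cF=\cF_j$. The three pairs $(X,Y)$, $(X',Y)$ and $(X,Y_{j+1})$ lie in $G_\delta$, so \eqref{eq:identity} gives
\[
\big||X'-Y_{j+1}|^2-1\big|\le3\delta+2\,|(X'-X)\cdot(Y_{j+1}-Y)|.
\]
By \eqref{eq:support}, $X'-X\in Q_j$. It follows from \eqref{eq:slab} that
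\[
\frac{R}{\delta}\lesssim\max\Big\{1,\ \frac1\delta\max_{u\in Q_j}|u\cdot(Y_{j+1}-Y)|\Big\}\lesssim\frac{|Q_j|}{|Q_{j+1}|}.
\]
Hence \eqref{it:chain} and Lemma \ref{lem:pin} yield
\[
\KL_\mu(X\mid\cF_{j+1})-\KL_\mu(X\mid\cF_j)\le\theta\,\E\log\frac{|Q_j|}{|Q_{j+1}|}+O(\ell).
\]
Summing over $j$, and combining with \eqref{eq:start} and \eqref{eq:end}, we obtain \eqref{eq:telescope}.

For \eqref{eq:duality}, note that every $u\in Q$ satisfies $|u|\lesssim1$ and $|u\cdot(Y_i-Y_1)|\le4\delta$ for all $i$. So $|u\cdot v|\lesssim\delta$ for all $v\in V_0$, and \eqref{eq:polar} gives $|Q||V_0|\lesssim\delta^d$. On the event $V\neq V_0$ we use $|Q||V|\lesssim1$ instead. The claim now follows from \eqref{eq:bad-event}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:incidence}}

We start with some reductions, each of which changes the measures by at most a constant factor. If $p+q=d-1$, we lower one of the exponents so that $a=b=\kappa$. In both cases we then have
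\begin{equation} \label{eq:numerology}
a,b\le\kappa\quad\text{and}\quad a+b+\kappa(p+q-d)=\kappa.
\end{equation}
Next, we partition $B(0,2)$ into finitely many sets of diameter at most $\delta$, and move the mass of each set to one of its points. It is thus enough to show, for finitely supported measures that are Frostman at all scales above a dyadic number $\delta_0\le1/4$, that
\begin{equation} \label{eq:goal}
\Gamma(\delta_0)\lesssim_\e\delta_0^{\theta-\e}\big(\|\mu\|\|\nu\|\big)^{1/2},\qquad\text{where }\theta=\kappa/2.
\end{equation}
We may assume that $\Gamma(\delta_0)>0$.

From now on, $\delta$ denotes a dyadic number in $[\delta_0,\infty)$ at which $\rho^{-\theta}\Gamma(\rho)$ is largest. Since $\delta_0^{-\theta}\Gamma(\delta_0)\le\delta^{-\theta}\Gamma(\delta)$, the bound \eqref{eq:goal} will follow from
\begin{equation} \label{eq:goal-2}
\delta^{-\theta}\Gamma(\delta)\lesssim_\e\max\{1,\delta^{-\e}\}\big(\|\mu\|\|\nu\|\big)^{1/2}.
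\end{equation}
If $\delta>1/4$ this is clear, because $\Gamma(\delta)\le\|\mu\|\|\nu\|$ and both masses are $O(1)$. Otherwise \eqref{eq:extremal} holds, and we are in the setting of \S\ref{subsec:pin}.

By Proposition \ref{prop:cell},
\[
\log\mu(S)\le\big(a+\kappa(p-d)\big)\log\delta+2\theta\log|Q|+O(1).
\]
Inserting this in \eqref{eq:telescope}, we get
\[
\log\frac{\Gamma(\delta)}{\|\nu\|}\le\big(a+\kappa(p-d)\big)\log\delta+\theta\,\E\log\big(|Q||W|\big)+O(n\ell).
\]
The sampling process is symmetric in $X$ and $Y$. So if
\[
Q'=\{v\in2V:|v\cdot(X_i-X)|\le2\delta\text{ for }1\le i\le n\},
\]
then we also have
\[
\log\frac{\Gamma(\delta)}{\|\mu\|}\le\big(b+\kappa(q-d)\big)\log\delta+\theta\,\E\log\big(|Q'||V|\big)+O(n\ell).
\]
We add these two inequalities and regroup the four volumes as $|Q||V|\cdot|Q'||W|$. By \eqref{eq:duality} and its symmetric counterpart, their total contribution is at most $\kappa d\log\delta+O(1+\log(1/\delta)/n)$. In view of \eqref{eq:numerology}, this gives
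\[
\log\frac{\Gamma(\delta)^2}{\|\mu\|\|\nu\|}\le\kappa\log\delta+O\Big(n\log\log(1/\delta)+\frac{\log(1/\delta)}{n}\Big).
\]
The implicit constant does not depend on $n$. Taking $n$ large in terms of $\e$ yields \eqref{eq:goal-2}, and completes the proof. \qed

\subsection{Examples, and the proof of Theorem \ref{thm:main}}

All our upper bounds on $\theta_d$ come from the following lemma.

\begin{lemma} \label{lem:blocks}
Fix $0\le\gamma_1\le\cdots\le\gamma_d\le1$. Suppose that for every small $\delta$ there are sets $A,B\subset B(0,3/2)$ with $|x-y|=1+O(\delta)$ for all $x\in A$, $y\in B$, which are images of the box $\prod_i[0,\delta^{\gamma_i}]$ under maps with bounded bi-Lipschitz constants. Then for $0<\alpha\le d$ and $k=\lceil\alpha\rceil$,
\[
\theta_d(\alpha)\le\phi:=\gamma_1+\cdots+\gamma_{k-1}+(\alpha-k+1)\gamma_k.
\]
\end{lemma}
\begin{proof}
Give the box the uniform measure of mass $\delta^\phi$, and let $\sigma$ be the sum of its images on $A$ and on $B$. Write $\phi=\sum_iw_i\gamma_i$, with $w_i\in[0,1]$ and $\sum_iw_i=\alpha$. For $s\ge0$,
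\[
\phi+\sum_i(s-\gamma_i)_+\ge\sum_iw_i\big(\gamma_i+(s-\gamma_i)_+\big)\ge\alpha s.
\]
Taking $r=\delta^s$, we see that $\sigma$ gives mass at most $C_0r^\alpha$ to every cube of side $r\le1$.

Let $M=\lceil\delta^{-\phi}\rceil$. Let $z_1,\ldots,z_M$ be independent uniform points of $B(0,1/4)$, and put $\widetilde\mu=\sum_i\sigma(\cdot-z_i)$. Fix a dyadic cube $J$ of side $r\in[\delta,1]$. The variables $\sigma(J-z_i)/(C_0r^\alpha)$ are independent and take values in $[0,1]$. The sum of their means is $O(M\delta^\phi r^{d-\alpha})=O(1)$. Hence
\[
\E\exp\big(\widetilde\mu(J)/(C_0r^\alpha)\big)\lesssim1.
\]
Only $O(\delta^{-d})$ such cubes meet $B(0,2)$. So for some choice of the $z_i$, we have $\widetilde\mu(J)\lesssim r^\alpha\log(1/\delta)$ for all of them.

Convolve $\widetilde\mu$ with the normalized indicator of $B(0,\delta)$, and divide by a large multiple of $\log(1/\delta)$. The result is an $\alpha$-Frostman measure $\mu$ on $B(0,2)$. Each of the $M$ translates of $A\times B$ contributes to the pairs at distance $1+O(\delta)$, so these pairs have $(\mu\times\mu)$-mass $\gtrsim\delta^\phi\log(1/\delta)^{-2}$.
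\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $m=\lfloor d/2\rfloor$ and $\alpha=m-1+t$, with $0\le t\le1$. Let $\lambda=t$ if $d$ is even, and $\lambda=t/2$ if $d$ is odd. The ranges in (i) and (ii) are those in which $2\lambda\le\frac{m-1}{m+1}$, and the window \eqref{eq:window} ends at $\lambda=1/2$.

If $0<2\lambda\le\frac{m-1}{m+1}$, then Theorem \ref{thm:incidence} applies with $\beta=\alpha$, $p=q=m$ and $\kappa=2\lambda$. It gives $\theta_d(\alpha)\ge\lambda$. The lower bound on the rest of the window follows because $\theta_d$ is non-decreasing.

It remains to show that $\theta_d(\alpha)\le\lambda$. Let $\Sigma$ be a fixed small cap of the sphere of radius $1/\sqrt2$ about the origin in $\R^m$. If $d=2m$, let $A$ and $B$ be $\delta$-thickenings of $\Sigma\times\{0\}$ and $\{0\}\times\Sigma$. Lemma \ref{lem:blocks} applies with $\gamma_1=\cdots=\gamma_{m-1}=0$ and all other $\gamma_i$ equal to $1$. It gives $\theta_d(\alpha)\le t$.

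If $d=2m+1$, thicken instead the sets
\[
\Sigma\times\{0\}\times[0,\delta^{1/2}]\quad\text{and}\quad\{0\}\times\Sigma\times[0,\delta^{1/2}].
\]
The last coordinate changes squared distances by $O(\delta)$. Now $\gamma_m=1/2$, and the lemma gives $\theta_d(\alpha)\le t/2$.
\end{proof}

\section{Applications and generalizations}
\label{sec:applications}

\subsection{Distance sets}

\begin{proof}[Proof of Corollary \ref{cor:distance-sets}]
Let $\alpha<\hdim(A)$ be positive, and let $\theta<\theta_d(\alpha)$. By Frostman's lemma, there is a non-zero $\alpha$-Frostman measure $\mu$ with compact support in $A$. Let $D>0$ be the diameter of this support. Push $\mu\times\mu$ forward under $(x,y)\mapsto|x-y|$, and let $\sigma$ be the restriction of the result to $[D/2,D]$. Then $\sigma$ is a non-zero measure on $\Delta(A)$.

For $r\in[D/2,D]$, dilating by $1/r$ and translating carries $\mu$ to a measure on $B(0,2)$ that is $\alpha$-Frostman up to a factor $O_D(1)$. Thus \eqref{eq:falconer-estimate} gives $\sigma([r-\delta,r+\delta])\lesssim_{D,\theta}\delta^\theta$, uniformly in $r$. By the mass distribution principle, $\hdim(\Delta(A))\ge\theta$. We conclude by letting $\alpha\uparrow\hdim(A)$ and using Theorem \ref{thm:main} and the monotonicity of $\theta_d$.
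\end{proof}

\subsection{Discretized incidences}

Following \cite{KatzTao01}, call a finite set $A$ a \emph{$(\delta,\alpha)$-set} if $\#(A\cap B(x,r))\le(r/\delta)^\alpha$ for all $x$ and all $r\ge\delta$. Giving each point mass $\delta^\alpha$ produces a $(\delta,\alpha)$-Frostman measure. So Theorem \ref{thm:incidence} has the following immediate consequence.

\begin{corollary}
Let $\alpha,\beta,\kappa$ be as in Theorem \ref{thm:incidence}. If $A,B\subset B(0,2)$ are a $(\delta,\alpha)$-set and a $(\delta,\beta)$-set, then
\[
\#\big\{(x,y)\in A\times B:\big||x-y|-1\big|\le\delta\big\}\lesssim_\e\delta^{(\kappa-\alpha-\beta)/2-\e}\,(\#A\cdot\#B)^{1/2}.
\]
\end{corollary}

Evenly spaced subsets of the spheres in Remark \ref{rem:sharp} show that this is sharp.

\subsection{Polynomial families}

For a general polynomial we do not track the cost of each pin. A count in the style of \cite{KST54} is enough.

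\begin{proof}[Proof of Theorem \ref{thm:polynomial}]
If (i) holds, then $A$ and $B$ carry non-zero Frostman measures of exponents $\alpha$ and $\beta$, so (ii) fails. We must show that one of (i) and (ii) holds. Implicit constants may depend on $F$, $U_1$ and $U_2$. Put $p=\lceil\alpha\rceil$ and $q=\lceil\beta\rceil$.

Write $F(x,y)=\zeta(x)\cdot\eta(y)$, where $\zeta$ and $\eta$ are polynomial maps into some $\R^k$. For $\mathbf{y}=(y_1,\ldots,y_k)\in U_2^k$, define
\begin{align*}
S_\delta(\mathbf{y})&=\{x\in U_1:|F(x,y_i)|\le\delta\text{ for all }i\},\\
T(\mathbf{y})&=\Big\{y\in U_2:\eta(y)\in\sum_i[-1,1]\,\eta(y_i)\Big\}.
\end{align*}
These are compact semialgebraic sets of bounded complexity, and $|F|\le k\delta$ on their product. Let $w(\delta)$ be the supremum of the radii $w$ with the following property: for some $\mathbf{y}$, a $p$-dimensional coordinate projection of $S_\delta(\mathbf{y})$ and a $q$-dimensional coordinate projection of $T(\mathbf{y})$ both contain balls of radius $w$. We set $w(\delta)=0$ if there is no such radius.

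The function $w$ is non-decreasing, and it is semialgebraic by the Tarski--Seidenberg theorem. If $w(0+)>0$, we pass to Hausdorff limits of the corresponding sets as $\delta\to0$. This gives compact sets $A$ and $B$ whose projections contain balls, with $F=0$ on $A\times B$, so (i) holds. If $w(0+)=0$, then $w(\delta)\lesssim\delta^{c_0}$ for some $c_0>0$, by \L ojasiewicz's inequality \cite{BCR98}. To deduce (ii), it therefore suffices to show that
\begin{equation} \label{eq:inradius}
w(\delta)\gtrsim\Gamma^{C},\qquad\text{where }\Gamma=(\mu\times\nu)\{|F|\le\delta\},
\end{equation}
for a constant $C$.

Among any $k+1$ vectors in $\R^k$, one is a linear combination of the others with coefficients in $[-1,1]$. By H\"older's inequality and symmetry,
\[
\Gamma^{k+1}\lesssim\int\nu\{y:|F(x,y)|\le\delta\}^{k+1}\,d\mu(x)\le(k+1)\int\mu(S_\delta(\mathbf{y}))\,\nu(T(\mathbf{y}))\,d\nu^k(\mathbf{y}).
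\]
All masses are $O(1)$. Hence for some $\mathbf{y}$, both $\mu(S_\delta(\mathbf{y}))$ and $\nu(T(\mathbf{y}))$ are $\gtrsim\Gamma^{k+1}$.

Let $S=S_\delta(\mathbf{y})$. For $i\ge p$ we have $v_i(S)\lesssim v_p(S)$. So Lemma \ref{lem:vitushkin} gives, for $0<\rho\le1$,
\[
\Gamma^{k+1}\lesssim\mu(S)\lesssim\rho^{\alpha-p+1}+v_p(S)\,\rho^{\alpha-d_1}.
\]
Choosing $\rho^{\alpha-p+1}$ to be a small multiple of $\Gamma^{k+1}$, we get $v_p(S)\gtrsim\Gamma^C$. Let $S'\subset\R^p$ be a projection of $S$ with measure $v_p(S)$. Its boundary is a null set of bounded complexity, so by Lemma \ref{lem:vitushkin} it meets $O(\rho^{1-p})$ cubes of a grid of side $\rho\le1$. If $\rho$ is a small multiple of $v_p(S)$, these cubes cannot cover $S'$, and so $S'$ contains a whole cube. The same argument applies to $T(\mathbf{y})$. This proves \eqref{eq:inradius}.
\end{proof}

\subsection{Falconer's estimate in dimensions four and five}

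Lattice examples show that $\theta_d(\alpha)<1$ for $\alpha<d/2$; see \cite{Falconer85, DFGMMPS16}. In dimensions $4$ and $5$, Lemma \ref{lem:blocks} shows that this persists well above $d/2$.

\begin{prop}
For $2<\alpha\le3$, we have $\theta_4(\alpha)\le\frac34(\alpha-1)$ and $\theta_5(\alpha)\le\frac34\alpha-1$. In particular, $\theta_4(\alpha)<1$ for $\alpha<7/3$, and $\theta_5(\alpha)<1$ for $\alpha<8/3$.
\end{prop}
\begin{proof}
Write $\R^d=\R^p\times\R^p\times\R^j\times\R$, with $(p,j)=(1,1)$ if $d=4$ and $(p,j)=(2,0)$ if $d=5$. Let
\[
A=\big\{(u,u',w,\tfrac12|u|^2+s)\big\},\qquad B=\big\{(u',u,w,1-\tfrac12|u|^2+s)\big\},
\]
where the parameters range over $u\in[0,\delta^{1/4}]^p$, $u'\in[0,\delta^{3/4}]^p$, $w\in[0,\delta^{1/2}]^j$ and $s\in[0,\delta]$. Suppose that $x\in A$ and $y\in B$ have first parameters $u_1$ and $u_2$. Then
\[
|x-y|^2=|u_1|^2+|u_2|^2+\big(1-\tfrac12|u_1|^2-\tfrac12|u_2|^2\big)^2+O(\delta)=1+O(\delta).
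\]
We may therefore apply Lemma \ref{lem:blocks}, with $(\gamma_i)=(\frac14,\frac12,\frac34,1)$ if $d=4$ and $(\gamma_i)=(\frac14,\frac14,\frac34,\frac34,1)$ if $d=5$.
\end{proof}

\end{document}
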